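\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbf R}
\newcommand{\mmt}[1]{\langle #1,#1,#1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\T}{\mathsf T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\title{A Lower Bound of 37 for $4\times4$ Matrix Multiplication\\
over Every Field, and Bounds for All Larger Sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
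  Wang proved that multiplying $3\times3$ matrices over $\F_2$ takes at
  least $21$ bilinear multiplications, and Tomar has since shown that the
  exact number is $23$. We extend Wang's bound to larger matrices. For
  every $n\ge4$ and every field, the rank of $n\times n$ matrix
  multiplication is at least $(5n^2-3n+6)/2$, an expression whose value
  at $n=3$ is $21$. More precisely, the rank is at least $37$ for $n=4$,
  at least $60$ for $n=5$, and at least
  $3n^2-3n+1-\lfloor(n-1)^2/4\rfloor$ in general. The previous bounds for
  $n=4$ and $n=5$ were $34$ and $53$, also over $\F_2$. The proof
  antisymmetrizes a decomposition and evaluates it at a triple of
  rank-one matrices. A short decomposition then produces a large space
  of triples of smaller matrices that satisfy commutation relations, and
  we bound the dimension of such spaces. No computation is used.
\end{abstract}

\section{Introduction}\label{sec:intro}

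Let $\R_{\F}(\mmt n)$ be the smallest number of products in a bilinear
algorithm that multiplies two $n\times n$ matrices over the field $\F$,
that is, the rank of the matrix multiplication tensor. For $n=3$ and
$\F=\F_2$ this number was determined in 2026 by a series of
computer-assisted proofs. For $n=4$ and $n=5$ the lower bounds have, to
our knowledge, not changed over any field since 2003.

\subsection{Previous work}

The rank of $\mmt2$ is seven~\cite{strassen69,winograd,hk}. Over an
arbitrary field, Bl\"aser~\cite{blaser99,blaser03} proved
\[
  \R_{\F}(\mmt n)\ge\max\bigl\{\tfrac52n^2-3n,\ 2n^2+n-2\bigr\}
  \qquad(n\ge3),
\]
which is $19$, $34$, and $53$ for $n=3,4,5$. Bounds of the form
$3n^2-o(n^2)$ are due to Shpilka~\cite{shpilka} over $\F_2$ and to
Landsberg~\cite{landsberg} over $\mathbb C$; see also Massarenti and
Raviolo~\cite{mr}. Their error terms are too large to improve on
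Bl\"aser's bounds at these sizes. In the other direction, $23$ products
suffice for $n=3$~\cite{laderman}, $47$ suffice for $n=4$ over
$\F_2$~\cite{fawzi}, and $93$ suffice for $n=5$~\cite{mp}.

For $\mmt3$ over $\F_2$, Wang obtained the lower bound
$20$~\cite{wang20} and then $21$~\cite{wang21}. The second proof combines
a table of bounds for restrictions of the first input with the capacity
method of D'Ambrosio. S.~Yang et al.~\cite{syang} gave another proof of
$21$, Rudich and Rousseau~\cite{rr} proved $22$, and Tomar~\cite{tomar}
proved that the rank is $23$. These arguments rely on computer searches
over restrictions of a nine-dimensional binary input space.

A separate line of work treats rectangular formats with one dimension
equal to two, over all fields. Shitov~\cite{shitov},
J.~Yang~\cite{jyang}, and Tsyganov et al.~\cite{tsyganov} obtain their
bounds by normalizing a decomposition at a generic rank-one input.

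\subsection{Our results}

Since the binary $3\times3$ rank is now known, we extend Wang's theorem
in the size of the matrices, and we do so over all fields.

\begin{theorem}\label{thm:four}
  For every field $\F$, $\R_{\F}(\mmt4)\ge37$.
\end{theorem}

In particular, $37\le\R_{\F_2}(\mmt4)\le47$. The same method covers all
larger sizes.

\begin{theorem}\label{thm:large}
  For every field $\F$, $\R_{\F}(\mmt5)\ge60$. Moreover, for every
  $n\ge2$,
  \[
    \R_{\F}(\mmt n)\ge3n^2-3n+1-\bigl\lfloor(n-1)^2/4\bigr\rfloor .
  \]
\end{theorem}

The first values are as follows.
\begin{center}
  \begin{tabular}{lrrrrr}
    \toprule
    $n$ & 4 & 5 & 6 & 7 & 8\\
    \midrule
    Bl\"aser~\cite{blaser99,blaser03} & 34 & 53 & 76 & 103 & 136\\
    this paper & 37 & 60 & 85 & 118 & 157\\
    \bottomrule
  \end{tabular}
\end{center}
Wang's bound of $21$ thus becomes the first case of a bound for all $n$.

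\begin{corollary}\label{cor:all}
  The inequality $\R_{\F}(\mmt n)\ge(5n^2-3n+6)/2$ holds over every field
  for $n\ge4$, and over $\F_2$ for every $n\ge3$.
\end{corollary}
\begin{proof}
  At $n=3,4,5$ the right side is $21$, $37$, $58$. The first case is
  \cite[Theorem~1.1]{wang21}, and the other two follow from the theorems
  above. For $n\ge6$, the bound of Theorem~\ref{thm:large} exceeds the
  right side by at least $(n^2-4n-9)/4>0$.
\end{proof}

We prove nothing new for $n=3$ itself. In particular, we do not obtain
the bound $22$ for $\mmt3$ over arbitrary fields.

\paragraph{The method.}
Antisymmetrizing an $r$-term decomposition writes an alternating
trilinear form on triples of matrices as a sum of $r$ determinants of
size three. We fix one argument, the \emph{base point}, to be a triple
of rank-one matrices. The resulting skew form has rank only $6n-4$, but
it is pulled back from a symplectic space of dimension at most $2r$. If
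the map to that space is almost injective, $r$ must be close to $3n^2$.
We choose the base point so that $n-1$ terms vanish there. If
$r=3n^2-2n-d$, the kernel then contains a space of dimension at least
$d$ that consists of triples of $(n-1)\times(n-1)$ matrices and behaves
like a space of commuting matrices. We show that $d\le3$ for $n=4$ and
$d\le5$ for $n=5$. For general $n$ we take a generic base point and
differentiate.

\paragraph{What is inherited, and what is added.}
Lower bounds from commutators and skew forms go back to
Strassen~\cite{strassen83}; see Landsberg and Ottaviani~\cite{lo} for
their generalization. Choosing inputs on which terms vanish is the idea
of the substitution method, on which \cite{blaser03,wang21} also rest.
Generic rank-one normalization is taken from Shitov~\cite{shitov}, and
the argument over finitely many supports in Lemma~\ref{lem:injective} is
a variant of J.~Yang's strong normalization~\cite{jyang}.
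Lemma~\ref{lem:flanders} is the classical argument of
Flanders~\cite{flanders}. Our dimension bounds are modeled on Schur's
bound $\lfloor m^2/4\rfloor+1$ for spaces of commuting $m\times m$
matrices~\cite{schur}.

We add the symplectic count at a base point in all three inputs, the
choice of a base point that removes $n-1$ terms while keeping control of
the kernel, and the dimension bounds for the spaces that arise.

\paragraph{Reading the paper.}
Section~\ref{sec:overview} proves the basic inequality and reduces
Theorem~\ref{thm:four} to two propositions, which are proved in
Section~\ref{sec:support}. Section~\ref{sec:large} proves
Theorem~\ref{thm:large}. Section~\ref{sec:limits} records consistency
checks and the limits of the argument.

\section{Proof overview: \texorpdfstring{$\R_{\F}(\mmt4)\ge37$}{the rank of <4,4,4> is at least 37}}\label{sec:overview}

\subsection{A skew form bounds the number of terms}

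A decomposition over a field is also one over its algebraic closure, so
we assume that $\F$ is algebraically closed. Let $n\ge2$, $m=n-1$, and
$M=\F^{n\times n}$. Fix a decomposition
\begin{equation}\label{eq:dec}
  \tr(XYZ)=\sum_{t=1}^r a_t(X)\,b_t(Y)\,c_t(Z)\qquad(X,Y,Z\in M)
\end{equation}
with nonzero linear forms $a_t,b_t,c_t$. The least possible $r$ is
$\R_{\F}(\mmt n)$. By \eqref{eq:dec}, the matrix $XY$ is a linear
function of the vector $(a_t(X)b_t(Y))_t$. Hence a linear relation among
such vectors gives the same relation among the matrix products. The
same holds for $YZ$ and $ZX$.

For a triple $\xi=(X,Y,Z)\in M^3$ put
\[
  \xi_t=\bigl(a_t(X),\,b_t(Y),\,c_t(Z)\bigr)\in\F^3 .
\]
A second triple is written $\xi'=(X',Y',Z')$. Given a base point
$w=(X_0,Y_0,Z_0)\in M^3$, define the alternating bilinear form
\[
  \omega(\xi,\xi')=\sum_{t=1}^r\det(w_t,\xi_t,\xi'_t).
\]
Expanding each determinant in its last argument and using
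\eqref{eq:dec} gives
\[
  \omega(\xi,\xi')=\tr\bigl(X'(Y_0Z-YZ_0)\bigr)
  +\tr\bigl(Y'(Z_0X-ZX_0)\bigr)+\tr\bigl(Z'(X_0Y-XY_0)\bigr).
\]
The radical of $\omega$ is therefore
\[
  N(w)=\{\xi:\ XY_0=X_0Y,\ \ YZ_0=Y_0Z,\ \ ZX_0=Z_0X\},
\]
which does not depend on the decomposition. The two objects that do
depend on it are
\[
  K(w)=\{t:w_t=0\},\qquad
  P(w)=\{\xi:\ \xi_t\in\F w_t\text{ for every }t\notin K(w)\}.
\]

\begin{lemma}[symplectic count]\label{lem:count}
  We have $w\in P(w)\subseteq N(w)$ and
  \[
    r-|K(w)|\ge\tfrac12\bigl(3n^2+\dim N(w)\bigr)-\dim P(w).
  \]
\end{lemma}
\begin{proof}
  Clearly $w\in P(w)$. For $t\notin K(w)$, the form
  $\det(w_t,\cdot,\cdot)$ is nondegenerate on the plane $\F^3/\F w_t$.
  Let $S$ be the orthogonal direct sum of these planes. The map
  $M^3\to S$, $\xi\mapsto(\xi_t\bmod w_t)_t$, has kernel $P(w)$ and pulls
  the form of $S$ back to $\omega$. Thus $P(w)\subseteq N(w)$, and the
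  image $I$ satisfies
  \[
    \dim I=3n^2-\dim P(w),\qquad
    \dim(I\cap I^\perp)=\dim N(w)-\dim P(w).
  \]
  The sum of these two numbers is at most
  $\dim I+\dim I^\perp=\dim S=2(r-|K(w)|)$.
\end{proof}

\subsection{Rank-one base points}

Let $x,y,z$ be column vectors and $u,v,\varphi$ row vectors, all of
length $n$. We call
\begin{equation}\label{eq:base}
  w=(xv,\ y\varphi,\ zu)\qquad\text{with}\qquad
  (vy)(\varphi z)(ux)\ne0
\end{equation}
a \emph{rank-one base point}. Its \emph{block space} is
\[
  B(w)=\{\xi:\ uX=0,\ Xy=0,\ \ vY=0,\ Yz=0,\ \ \varphi Z=0,\ Zx=0\}.
\]
We have
$\F^n=\F x\oplus\ker u=\F y\oplus\ker v=\F z\oplus\ker\varphi$.
An element of $B(w)$ is thus the same as a triple of linear maps
\[
  X:\ker v\to\ker u,\qquad Y:\ker\varphi\to\ker v,\qquad
  Z:\ker u\to\ker\varphi .
\]
After choosing bases of the three kernels, we regard it as a triple of
$m\times m$ matrices. This identification respects the products $XY'$,
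$YZ'$, and $ZX'$. Put $D(w)=P(w)\cap B(w)$.

\begin{lemma}[rank-one inequality]\label{lem:rankone}
  For every rank-one base point $w$,
  \[
    r\ge3n^2-3n+1+|K(w)|-\dim D(w).
  \]
\end{lemma}
\begin{proof}
  The equation $XY_0=X_0Y$ reads $(Xy)\varphi=x(vY)$. It holds exactly
  when $Xy=\alpha x$ and $vY=\alpha\varphi$ for some scalar $\alpha$.
  Likewise, the other two equations of $N(w)$ say that
  \[
    Yz=\beta y,\quad\varphi Z=\beta u,\qquad
    Zx=\gamma z,\quad uX=\gamma v
  \]
  for some $\beta,\gamma$. Computing $vYz$ and $uXy$ in two ways gives
  $\alpha(\varphi z)=\beta(vy)$ and $\alpha(ux)=\gamma(vy)$. Hence
  $(\alpha,\beta,\gamma)=\lambda(vy,\varphi z,ux)$ for some $\lambda$,
  and then $\xi-\lambda w\in B(w)$. It follows that
  $N(w)=\F w\oplus B(w)$ and $P(w)=\F w\oplus D(w)$. Substitute
  $\dim N(w)=3m^2+1$ and $\dim P(w)=1+\dim D(w)$ in
  Lemma~\ref{lem:count}.
\end{proof}

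\subsection{Linked spaces and the bound 37}

Call a linear space $D$ of triples of $m\times m$ matrices
\emph{linked} if
\begin{enumerate}
  \item[(L1)] each of the projections $\xi\mapsto X$, $\xi\mapsto Y$,
    $\xi\mapsto Z$ is injective on $D$;
  \item[(L2)] $XY'=X'Y$ and $ZX'=Z'X$ for all $\xi,\xi'\in D$.
\end{enumerate}
No relation between $Y$ and $Z$ is required. Every subspace of a linked
space is linked. An example is the space of triples $(X,X,X)$ with $X$
in a space of commuting matrices.

\begin{proposition}[reduction to a linked space]\label{prop:reduction}
  If $\mmt n$ has an $r$-term decomposition, then there is a linked space
  of triples of $(n-1)\times(n-1)$ matrices of dimension at least
  $3n^2-2n-r$.
\end{proposition}

\begin{proposition}[linked spaces of size three]\label{prop:three}
  A linked space of triples of $3\times3$ matrices has dimension at most
  three.
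\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
  For $n=4$, the two propositions give $40-r\le3$.
\end{proof}

\section{The two propositions supporting the proof}\label{sec:support}

\subsection{Choosing the base point}

We take the rows $u,v,\varphi$ generic and use the columns $x,y,z$ to
make terms vanish. For $S\subseteq\{1,\ldots,r\}$ let
\[
  M^a_S=\{X\in M:\ a_t(X)=0\text{ for all }t\notin S\},
\]
and define $M^b_S$ and $M^c_S$ in the same way. The three rows determine
linear forms on column vectors,
\[
  \alpha_t(x)=a_t(xv),\qquad\beta_t(y)=b_t(y\varphi),\qquad
  \gamma_t(z)=c_t(zu),
\]
which we also regard as rows. Choose $u,v,\varphi$ with the following
properties.
\begin{enumerate}
  \item[(G1)] For every $S$, the row $u$ does not annihilate $M^a_S$
    unless $M^a_S=0$. The same holds for $v$ and $M^b_S$, and for
    $\varphi$ and $M^c_S$.
  \item[(G2)] For every set $J$ of at most $n-1$ indices,
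    \[
      u\notin\spn\{\alpha_t:t\in J\},\qquad
      v\notin\spn\{\beta_t:t\in J\},\qquad
      \varphi\notin\spn\{\gamma_t:t\in J\}.
    \]
\end{enumerate}
Such a choice exists. Each condition in (G1) excludes a proper linear
subspace. For fixed $J$, the pairs $(v,u)$ violating the first condition
in (G2) form the image of a polynomial map from $\F^n\times\F^{|J|}$,
so they lie in a proper subvariety of $\F^{2n}$. The other two conditions
are analogous. Finitely many proper subvarieties do not cover $\F^{3n}$.

\begin{lemma}[removing $n-1$ terms]\label{lem:greedy}
  There are a rank-one base point $w$ with rows $u,v,\varphi$ and a set
  $J\subseteq K(w)$ of size $n-1$ such that each of the families
  $(\alpha_t)_{t\in J}$, $(\beta_t)_{t\in J}$, $(\gamma_t)_{t\in J}$ is
  linearly independent.
\end{lemma}
\begin{proof}
  Start with $J=\varnothing$. Suppose that $|J|\le n-1$ and that the three
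  families are independent. By (G2) there are $x,y,z$ with
  \[
    \alpha_t(x)=\beta_t(y)=\gamma_t(z)=0\quad(t\in J),\qquad
    (vy)(\varphi z)(ux)\ne0 .
  \]
  If $|J|=n-1$, these vectors give the required base point. Otherwise
  evaluate \eqref{eq:dec} at this point:
  \[
    \sum_{t=1}^r\alpha_t(x)\beta_t(y)\gamma_t(z)=(vy)(\varphi z)(ux)\ne0 .
  \]
  Some index $t$ has $\alpha_t(x)$, $\beta_t(y)$, $\gamma_t(z)$ all
  nonzero. Adding it to $J$ keeps the three families independent, and we
  repeat.
\end{proof}

\begin{lemma}[injective projections]\label{lem:injective}
  For this base point $w$, the three projections are injective on $P(w)$.
\end{lemma}
\begin{proof}
  Let $S=\{t:a_t(xv)=0\}$. If $Y\in M^b_S$, then $a_t(xv)b_t(Y)=0$ for
  every $t$, so $xvY=0$. Thus $v$ annihilates $M^b_S$, and (G1) gives
  $M^b_S=0$.

  Now let $\xi\in P(w)$ have $X=0$. For $t\notin S$, the vector $\xi_t$ is
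  a multiple of $w_t$. Its first coordinate is zero while that of $w_t$
  is not, so $\xi_t=0$. Hence $Y\in M^b_S=0$. The cyclic versions of this
  argument show that $Y=0$ implies $Z=0$ and that $Z=0$ implies $X=0$.
\end{proof}

The set $K(w)$ can be larger than $J$. In the next proof, each
additional index adds one to the bound of Lemma~\ref{lem:rankone} and
costs one linear condition, so the two effects cancel.

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
  Take $w$ and $J$ from Lemma~\ref{lem:greedy}, write $K=K(w)$, and put
  \[
    D=\{\xi\in D(w):\ a_t(X)=0\text{ for all }t\in K\setminus J\}.
  \]
  By Lemma~\ref{lem:rankone},
  \[
    \dim D\ge\dim D(w)-|K|+(n-1)\ge3n^2-2n-r .
  \]
  Lemma~\ref{lem:injective} gives (L1). To prove (L2), let
  $\xi,\xi'\in D$ and set
  \[
    \rho_t=a_t(X)b_t(Y')-a_t(X')b_t(Y).
  \]
  For $t\notin K$ we have $\rho_t=0$, because $\xi_t$ and $\xi'_t$ are
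  multiples of $w_t$. For $t\in K\setminus J$ we have $\rho_t=0$ by the
  definition of $D$. Therefore
  \begin{equation}\label{eq:error}
    \tr\bigl((XY'-X'Y)Z''\bigr)=\sum_{t\in J}\rho_t\,c_t(Z'')
    \qquad(Z''\in M).
  \end{equation}
  Take $Z''=eu$ for an arbitrary column $e$. The left side vanishes since
  $uX=uX'=0$, so $\sum_{t\in J}\rho_t\gamma_t=0$. By independence all
  $\rho_t$ vanish, and \eqref{eq:error} gives $XY'=X'Y$.

  In the same way, $\sigma_t=c_t(Z)a_t(X')-c_t(Z')a_t(X)$ vanishes for
  $t\notin J$, and
  \[
    \tr\bigl((ZX'-Z'X)Y''\bigr)=\sum_{t\in J}\sigma_t\,b_t(Y'')
    \qquad(Y''\in M).
  \]
  Taking $Y''=e\varphi$ and using $\varphi Z=\varphi Z'=0$ gives
  $\sum_{t\in J}\sigma_t\beta_t=0$. Hence all $\sigma_t$ vanish and
  $ZX'=Z'X$.
\end{proof}

\subsection{Bounding a linked space}\label{sec:linked}

In this subsection and in Section~\ref{sec:five}, $D$ is an arbitrary
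linked space of triples of $m\times m$ matrices, and $\cX,\cY,\cZ$ are its
three projections. The letters $e,f$ denote columns and $g,h$ denote
rows. For a space $U$ of columns and a space $H$ of rows, $UH$ is the
span of the matrices $fh$ with $f\in U$ and $h\in H$. The map
\begin{equation}\label{eq:sym}
  (X,Y,Z)\longmapsto(X^{\T},Z^{\T},Y^{\T})
\end{equation}
takes linked spaces to linked spaces. It exchanges the two numbers
\[
  p=\max_e\dim\cY e,\qquad q=\max_h\dim h\cZ .
\]

\begin{lemma}[a common image line]\label{lem:line}
  Let $\mathcal L$ be a space of matrices with $\dim\mathcal L\ge2$ and
  $\dim\mathcal Le\le1$ for every column $e$. Then the images of all
  matrices in $\mathcal L$ lie in one line.
\end{lemma}
\begin{proof}
  Let $Y,Y'\in\mathcal L$, and view their rows $\ell_i,\ell'_i$ as linear
  forms in $e$. The hypothesis gives $\ell_i\ell'_j=\ell_j\ell'_i$ for all
  $i,j$. If two rows of $Y$ are independent, unique factorization shows
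  that $Y'$ is a scalar multiple of $Y$. This would force
  $\dim\mathcal L=1$. So every nonzero element has rank one. Two nonzero
  elements have the same image, as we see by applying them to a column
  outside both kernels.
\end{proof}

For a column $e$ let $D_e=\{\xi\in D:Ye=0\}$. If $\xi\in D_e$, then
$XY'e=X'Ye=0$ for every $\xi'\in D$. Thus
\begin{equation}\label{eq:kill}
  X(\cY e)=0\quad\text{for }\xi\in D_e,\qquad
  \dim D_e=\dim D-\dim\cY e .
\end{equation}

\begin{lemma}[evaluation spaces]\label{lem:eval}
  Suppose that $\dim D>m$.
  \begin{enumerate}
    \item We have $2\le p,q\le m-1$, and $\dim\cX e\le m-1$ for every $e$.
    \item If $\dim D=2m-2$ and $p=m-1$, there are a space $U$ of columns
      of dimension $m-1$ and a nonzero row $g$ such that $Ug\subseteq\cX$
      and every $X\in\cX$ has its columns in $U$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Every $D_e$ contains a nonzero element, and its first component is
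  nonzero by (L1). So \eqref{eq:kill} gives $p\le m-1$. If $p\le1$,
  Lemma~\ref{lem:line} would give $\dim\cY\le m$, contrary to (L1). The
  bounds on $q$ follow from \eqref{eq:sym}. Given $e$, choose a nonzero
  $\xi\in D$ with $Xe=0$. Then $ZX'e=Z'Xe=0$ for all $\xi'\in D$. Since
  $Z\ne0$, the space $\cX e$ is proper.

  For the second part, choose $e$ with $\dim\cY e=m-1$ and a nonzero row
  $g$ annihilating $\cY e$. By \eqref{eq:kill} and (L1), the first
  components of $D_e$ form a space $Ug$ with $\dim U=m-1$. If $ge'\ne0$,
  then $\cX e'\supseteq U$, and the first part forces $\cX e'=U$. The
  columns $e'$ with $ge'\ne0$ span $\F^m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:three}]
  Suppose that $m=3$ and $\dim D=4$. Lemma~\ref{lem:eval} gives $p=q=2$.
  Its second part, together with \eqref{eq:sym}, places the columns of
  all $X\in\cX$ in a plane $U$ and their rows in a plane $H$. By
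  dimension, $\cX=UH$.

  Let $\xi\in D$ have $X=fh$ with $0\ne f\in U$ and $h\in H$. Choose
  $f'\in U$ independent of $f$. For any $h'\in H$, there is $\xi'\in D$
  with $X'=f'h'$, and (L2) gives $f(hY')=f'(h'Y)$. Hence $h'Y=0$. Such
  elements $\xi$ span $D$, so $H$ annihilates all of $\cY$. The matrices
  in $\cY$ therefore have their images in one line. This gives
  $\dim\cY\le3$, contrary to (L1).
\end{proof}

\section{\texorpdfstring{$\R_{\F}(\mmt5)\ge60$}{The rank of <5,5,5> is at least 60} and larger sizes}\label{sec:large}

Both parts of Theorem~\ref{thm:large} use the following standard fact.

\begin{lemma}[first-order condition, after Flanders~\cite{flanders}]\label{lem:flanders}
  Let $L_0,L_1$ be linear maps between the same finite-dimensional
  spaces. If $\rank(L_0+\varepsilon L_1)\le\rank L_0$ for infinitely many
  $\varepsilon\in\F$, then $L_1(\ker L_0)\subseteq\im L_0$.
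\end{lemma}
\begin{proof}
  Let $L_0s_1,\ldots,L_0s_k$ be a basis of $\im L_0$, and let $L_0s=0$. For
  infinitely many $\varepsilon\ne0$, the $k+1$ vectors
  $(L_0+\varepsilon L_1)s_i$ and $L_1s$ lie in a space of dimension at
  most $k$. Their exterior product is a polynomial in $\varepsilon$, so it
  also vanishes at $\varepsilon=0$.
\end{proof}

\subsection{Linked spaces of size four}\label{sec:five}

\begin{lemma}[two-dimensional evaluations]\label{lem:ptwo}
  If $m=4$, $\dim D=6$, and $p=2$, then all matrices in $\cX$ annihilate
  a common two-dimensional space of columns.
\end{lemma}
\begin{proof}
  Choose $e$ such that $L=\cY e$ has dimension two, so that $\dim D_e=4$.
  Let $\cY_e$ be the second projection of $D_e$. For any column $e'$,
  apply Lemma~\ref{lem:flanders} to the maps $Y\mapsto Ye$ and
  $Y\mapsto Ye'$ on $\cY$. It shows that $\cY_ee'\subseteq L$.

  The matrices that annihilate $e$ and have image in a given line form a
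  space of dimension three. So $\cY_e$ has no common image line. By
  Lemma~\ref{lem:line}, $\cY_ee'=L$ for all $e'$ in a nonempty
  Zariski-open set. Since $p=2$, we have $\cY e'=L$ for these $e'$. Hence
  every matrix in $\cY$ has image in $L$.

  Put $D_0=\{\xi\in D:XL=0\}$. By \eqref{eq:kill} it contains $D_e$, and
  also $D_{e'}$ for every $e'$ in the open set. Both spaces have dimension
  four, and they differ because $\cY_ee'\ne0$. Thus $\dim D_0\ge5$.
  Suppose that $\xi'\in D\setminus D_0$. For every $\xi\in D_0$ we have
  $X'Y=XY'=0$, so the image of $Y$ lies in $L\cap\ker X'$. This space has
  dimension at most one, and (L1) gives $\dim D_0\le4$, a contradiction.
  Therefore $D_0=D$.
\end{proof}

\begin{proposition}[linked spaces of size four]\label{prop:four}
  A linked space of triples of $4\times4$ matrices has dimension at most
  five.
\end{proposition}
\begin{proof}
  Suppose that $\dim D=6$. By Lemma~\ref{lem:eval}, $p,q\in\{2,3\}$. If
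  $p=2$, Lemma~\ref{lem:ptwo} places the rows of all $X\in\cX$ in a plane.
  If $q=2$, the same holds for their columns, by \eqref{eq:sym}. So
  $p=q=2$ would give $\dim\cX\le4$. If $p=3$, the columns span a
  three-dimensional space by Lemma~\ref{lem:eval}, and hence $q=3$.
  Symmetrically, $q=3$ implies $p=3$. We conclude that $p=q=3$.

  Lemma~\ref{lem:eval} and its transpose now give three-dimensional
  spaces $U$ of columns and $H$ of rows, and nonzero $f_0\in U$ and
  $g\in H$, with
  \[
    Ug+f_0H\subseteq\cX\subseteq UH .
  \]
  The space on the left has dimension five. Write $U=\F f_0\oplus U_1$ and
  $H=\F g\oplus H_1$. Since $\dim\cX=6$, there is a nonzero
  $X_1\in\cX\cap U_1H_1$. Let $h_1\in H_1$ be a nonzero row of $X_1$.

  For $X\in\cX$, write $Y(X)$ for the second component of the element of
  $D$ with first component $X$. The space
  \[
    \cX_0=\{X\in\cX:\ hY(X)=0\text{ for all }h\in H\}
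  \]
  has dimension at most four by (L1), since the corresponding matrices
  $Y(X)$ have their images in one line. We exhibit five independent
  elements of it. Let $h\in H$ be arbitrary.
  \begin{itemize}
    \item For $f\in U\setminus\F f_0$, (L2) gives
      $f\,gY(f_0h)=f_0\,hY(fg)$. Both sides must vanish, so $fg\in\cX_0$.
      These $f$ span $U$, and hence $Ug\subseteq\cX_0$.
    \item Next, $X_1Y(f_0h)=f_0\,hY(X_1)$. The left side has columns in
      $U_1$ and the right side has columns in $\F f_0$, so both vanish.
      Thus $X_1\in\cX_0$ and $h_1Y(f_0h)=0$.
    \item Finally, $f_0\,hY(f_0h_1)=f_0\,h_1Y(f_0h)=0$, so
      $f_0h_1\in\cX_0$.
  \end{itemize}
  The sum $Ug+\F X_1+\F f_0h_1$ is direct and has dimension five, a
  contradiction.
\end{proof}

\subsection{A generic base point}

We return to the decomposition \eqref{eq:dec}, with $n\ge2$ arbitrary.
Consider the rank-one base points for which all the numbers $a_t(X_0)$,
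$b_t(Y_0)$, $c_t(Z_0)$ are nonzero. Such points exist, because rank-one
matrices span $M$. Among them, choose $w$ with $\dim P(w)$ minimal. Then
$K(w)=\varnothing$. The three projections are injective on $P(w)$, since
each coordinate of $\xi_t\in\F w_t$ determines the other two.

\begin{lemma}[vanishing products]\label{lem:vanish}
  For all $\xi,\xi'\in D(w)$ we have $XY'=YZ'=ZX'=0$.
\end{lemma}
\begin{proof}
  By cyclic symmetry it suffices to prove $YZ'=0$. The space $P(w)$ is the
  solution space of the linear system
  \[
    b_t(Y)c_t(Z_0)=b_t(Y_0)c_t(Z),\qquad
    a_t(X)b_t(Y_0)=a_t(X_0)b_t(Y)\qquad(1\le t\le r).
  \]
  Let $X_1$ be a matrix of the form $xh$ or $ev$, where $h$ is a row and
  $e$ is a column. For all but finitely many $\varepsilon$, the triple
  $(X_0+\varepsilon X_1,Y_0,Z_0)$ is again one of the base points under
  consideration. By the choice of $w$, the rank of its system is at most
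  the rank at $\varepsilon=0$. For $\xi\in D(w)$,
  Lemma~\ref{lem:flanders} therefore gives a triple
  $(\dot X,\dot Y,\dot Z)$ such that, for every $t$,
  \begin{align}
    b_t(\dot Y)c_t(Z_0)&=b_t(Y_0)c_t(\dot Z),\label{eq:dot1}\\
    a_t(\dot X)b_t(Y_0)&=a_t(X_0)b_t(\dot Y)+a_t(X_1)b_t(Y).\label{eq:dot2}
  \end{align}
  Multiplying \eqref{eq:dot2} by $c_t(Z_0)/b_t(Y_0)$ gives
  $a_t(\dot X)c_t(Z_0)=a_t(X_0)c_t(\dot Z)+a_t(X_1)c_t(Z)$. Consequently
  \begin{equation}\label{eq:dotmat}
    \dot XY_0=X_0\dot Y+X_1Y,\qquad Z_0\dot X=\dot ZX_0+ZX_1 .
  \end{equation}
  These equations still hold after subtracting a multiple of $w$ from
  $(\dot X,\dot Y,\dot Z)$, so we may assume $u\dot Xy=0$. Multiply the
  first equation of \eqref{eq:dotmat} by $u$ on the left and the second by
  $y$ on the right. This yields
  \[
    (ux)\,v\dot Y=-uX_1Y,\qquad (vy)\,\dot Zx=-ZX_1y .
  \]

  Apply this construction to $\xi$ with $X_1=xh$, and to $\xi'$ with
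  $X_1=ev$. Since $Zx=0$ and $vY'=0$, the resulting triples satisfy
  \[
    v\dot Y=-hY,\quad\dot Zx=0,\qquad v\dot Y'=0,\quad\dot Z'x=-Z'e .
  \]
  By \eqref{eq:dot1}, $b_t(\dot Y)c_t(\dot Z')=b_t(\dot Y')c_t(\dot Z)$ for
  every $t$, so $\dot Y\dot Z'=\dot Y'\dot Z$. Multiplying by $v$ on the
  left and by $x$ on the right gives $hYZ'e=0$. As $h$ and $e$ are
  arbitrary, $YZ'=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
  For $n=5$, Propositions~\ref{prop:reduction} and~\ref{prop:four} give
  $65-r\le5$.

  For general $n$, take the generic base point above and put
  $d=\dim D(w)$. Regard the elements of $D(w)$ as triples of $m\times m$
  matrices. Let $k_1,k_2,k_3$ be the dimensions of the spaces spanned by
  the columns of all first, second, and third components, respectively.
  By Lemma~\ref{lem:vanish}, every first component annihilates the columns
  of every second component, and cyclically. Injectivity of the
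  projections gives
  \[
    d\le k_1(m-k_2),\qquad d\le k_2(m-k_3),\qquad d\le k_3(m-k_1).
  \]
  Multiplying these inequalities, we get
  $d^3\le\prod_{i=1}^3k_i(m-k_i)\le\lfloor m^2/4\rfloor^3$.
  Lemma~\ref{lem:rankone} now gives
  $r\ge3n^2-3n+1-\lfloor m^2/4\rfloor$.
\end{proof}

\section{Verification and limitations}\label{sec:limits}

The proofs of Theorems~\ref{thm:four} and~\ref{thm:large} use no
computation and no earlier lower bound. They never divide by an integer
in $\F$, so they hold in every characteristic. The only imported bound is
Wang's theorem, in the case $n=3$ of Corollary~\ref{cor:all}.

The smaller sizes give a consistency check. A linked space has dimension
at most one when $m=1$. It has dimension at most two when $m=2$, since
otherwise Lemma~\ref{lem:eval} would give $2\le p\le1$.
Proposition~\ref{prop:reduction} therefore recovers the exact value $7$
for $n=2$ and Bl\"aser's bound $19$ for $n=3$.

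The bound that the reduction suggests is $\R_{\F}(\mmt n)\ge3n^2-2n$ for
$n\ge3$, with values $21$, $40$, and $65$ at $n=3,4,5$. We do not prove
it: our bounds fall short by three at $n=4$ and by five at $n=5$.
Propositions~\ref{prop:three} and~\ref{prop:four} cannot be sharpened,
because there are commutative algebras of $3\times3$ and $4\times4$
matrices of dimensions three and five. Further progress by this method
would have to show that such linked spaces do not arise from a short
decomposition. That argument would have to use $n\ge3$, since Strassen's
algorithm does produce a nonzero linked space. Finally, our general bound
has leading term $\frac{11}4n^2$, so the bounds $3n^2-o(n^2)$ of
\cite{shpilka,landsberg} are stronger for sufficiently large $n$ over the
fields to which they apply.

\begin{thebibliography}{99}\raggedright

\bibitem{blaser99} M.~Bl\"aser.
A $\frac52n^2$-lower bound for the rank of $n\times n$-matrix
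multiplication over arbitrary fields.
In \emph{Proc.\ 40th FOCS}, 45--50, 1999.

\bibitem{blaser03} M.~Bl\"aser.
On the complexity of the multiplication of matrices of small formats.
\emph{J. Complexity} 19 (2003), 43--60.

\bibitem{fawzi} A.~Fawzi et al.
Discovering faster matrix multiplication algorithms with reinforcement
learning. \emph{Nature} 610 (2022), 47--53.

\bibitem{flanders} H.~Flanders.
On spaces of linear transformations with bounded rank.
\emph{J. London Math. Soc.} 37 (1962), 10--16.

\bibitem{hk} J.~E. Hopcroft and L.~R. Kerr.
On minimizing the number of multiplications necessary for matrix
multiplication. \emph{SIAM J. Appl. Math.} 20 (1971), 30--36.

\bibitem{laderman} J.~D. Laderman.
A noncommutative algorithm for multiplying $3\times3$ matrices using 23
multiplications. \emph{Bull. Amer. Math. Soc.} 82 (1976), 126--128.

\bibitem{landsberg} J.~M. Landsberg.
New lower bounds for the rank of matrix multiplication.
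\emph{SIAM J. Comput.} 43 (2014), 144--149.

\bibitem{lo} J.~M. Landsberg and G.~Ottaviani.
New lower bounds for the border rank of matrix multiplication.
\emph{Theory of Computing} 11 (2015), 285--298.

\bibitem{mr} A.~Massarenti and E.~Raviolo.
The rank of $n\times n$ matrix multiplication is at least
$3n^2-2\sqrt2n^{3/2}-3n$. \emph{Linear Algebra Appl.} 438 (2013),
4500--4509; corrigendum, 445 (2014), 369--371.

\bibitem{mp} J.~Moosbauer and M.~Poole.
Flip graphs with symmetry and new matrix multiplication schemes.
In \emph{Proc.\ ISSAC}, 2025.

\bibitem{rr} I.~Rudich and L.-M. Rousseau.
Lower bound of 22 for $3\times3$ matrix multiplication over the integers.
arXiv:2610.01639, 2026.

\bibitem{schur} I.~Schur.
Zur Theorie der vertauschbaren Matrizen.
\emph{J. Reine Angew. Math.} 130 (1905), 66--76.

\bibitem{shitov} Y.~Shitov.
Determining the tensor rank of $(2,2,M)$ matrix multiplication with
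GPT-5.6 Sol. Preprint, doi:10.13140/RG.2.2.29432.61441, 2026.

\bibitem{shpilka} A.~Shpilka.
Lower bounds for matrix product.
\emph{SIAM J. Comput.} 32 (2003), 1185--1200.

\bibitem{strassen69} V.~Strassen.
Gaussian elimination is not optimal.
\emph{Numer. Math.} 13 (1969), 354--356.

\bibitem{strassen83} V.~Strassen.
Rank and optimal computation of generic tensors.
\emph{Linear Algebra Appl.} 52/53 (1983), 645--685.

\bibitem{tomar} T.~S. Tomar.
The rank of $3\times3$ matrix multiplication over $\F_2$ is 23.
arXiv:2610.11823, 2026.

\bibitem{tsyganov} A.~Tsyganov, U.~Parkina, S.~Samsonov, and M.~Rakhuba.
A lower bound for $\langle3,2,m\rangle$ matrix multiplication.
arXiv:2609.22054, 2026.

\bibitem{wang20} C.~Wang.
Automated lower bounds for bilinear complexity over finite fields.
arXiv:2603.07280, 2026.

\bibitem{wang21} C.~Wang.
A lower bound of 21 for $3\times3$ matrix multiplication over $\F_2$.
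arXiv:2609.06725, 2026.

\bibitem{winograd} S.~Winograd.
On multiplication of $2\times2$ matrices.
\emph{Linear Algebra Appl.} 4 (1971), 381--388.

\bibitem{jyang} J.~Yang.
New lower bounds on tensor rank of $(n,2,m)$ matrix multiplication with
GPT-6. arXiv:2609.14393, 2026.

\bibitem{syang} S.~Yang et al.
A structural proof of the lower bound 21 for $3\times3$ matrix
multiplication over $\F_2$. arXiv:2609.18722, 2026.

\end{thebibliography}

\end{document}
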